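\documentclass[12pt]{article}
\usepackage{a4,enumerate,amssymb,amsthm,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\newcommand\size[1]{\left|{#1}\right|}
\newcommand\eps{\varepsilon}
\newcommand\sm{\setminus}
\newcommand\sub{\subseteq}
\newcommand\CC{\mathcal C}
\newcommand\II{\mathcal I}
\newcommand\MM{\mathcal M}
\newcommand\rank{\mathrm{rank}}
\newcommand\lk{\mathrm{lk}}

\title{\textbf{Independent transversals in graphs\\with few 4-cycles}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We prove that if a graph has maximum degree $\Delta$ and each of its
  edges lies in $o(\Delta^2)$ cycles of length four, then every
  partition of its vertices into parts of size at least
  $(1+o(1))\Delta$ has an independent transversal. In particular,
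  excluding any fixed bipartite subgraph asymptotically halves
  Haxell's bound $2\Delta$.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}\label{sec:intro}

An \emph{independent transversal} of a partition of the vertex set of
a graph $G$ is an independent set of $G$ with exactly one vertex in
each part. By a well-known theorem of Haxell~\cite{Hax}, it exists
whenever the parts are large compared with the degrees:

\begin{theorem}\label{t:haxell}
  If $G$ has maximum degree at most $\Delta\geq1$, then every
  partition of $V(G)$ into parts of size at least $2\Delta$ has an
  independent transversal.
\end{theorem}
(All graphs in this paper are finite and simple. We write $N(v)$ for
the set of neighbors of a vertex $v$. A cycle or a subgraph need not
be induced unless we say so.)

Szab\'{o} and Tardos~\cite{ST} showed that $2\Delta$ cannot be
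replaced by $2\Delta-1$. Their examples are disjoint unions of copies
of $K_{\Delta,\Delta}$, which raises the question of what happens in
graphs without such dense pieces. The most one can hope for is a bound
close to $\Delta$, since parts of size $\Delta$ are too small even for
a disjoint union of stars.

A bound close to $\Delta$ is known under an assumption on the
\emph{partition}. The following result is due to Loh and
Sudakov~\cite{LS} (see~\cite{GS,KK} for a version with average
degrees):

\begin{theorem}\label{t:ls}
  For every $\eps>0$ there is $\gamma>0$ with the following property.
  If $G$ has maximum degree at most $\Delta$, then a partition of
  $V(G)$ into parts of size at least $(1+\eps)\Delta$ has an
  independent transversal, provided that no vertex has more than
  $\gamma\Delta$ neighbors in a single part.
\end{theorem}

Less is known if the partition is arbitrary and only the \emph{graph}
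is restricted. Aharoni, Holzman, Howard and Spr\"{u}ssel~\cite{AHHS}
proved that parts of size $2\Delta-1$ suffice unless $G$ has many
components isomorphic to $K_{\Delta,\Delta}$. Haxell and
Wdowinski~\cite{HW:stability} obtained a stability theorem for parts
of size close to $2\Delta$. At the other extreme, Aharoni, Berger and
Ziv~\cite{ABZ:tree,ABZ:weighted} showed that parts of size $\Delta+1$
suffice for chordal graphs. Recently, Aharoni, Berger and
Jo\'{o}~\cite[Section~4]{ABJ} raised the possibility that the last
result only requires the absence of induced 4-cycles. More generally,
they suggested that Theorem~\ref{t:haxell} may be strengthened by
excluding small induced complete bipartite graphs. As far as we know,
no bound asymptotic to $\Delta$ has been available even for graphs of
large girth.

Our main result gives such a bound for all graphs in which 4-cycles
are rare. Note that an edge can lie in up to $(\Delta-1)^2$ of them.

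\begin{theorem}\label{t:main}
  For every $\eps>0$ there are $\gamma>0$ and $\Delta_0$ with the
  following property. Let $G$ be a graph of maximum degree at most
  $\Delta$, where $\Delta\geq\Delta_0$, in which every edge lies in at
  most $\gamma\Delta^2$ cycles of length four. Then every partition of
  $V(G)$ into parts of size at least $(1+\eps)\Delta$ has an
  independent transversal.
\end{theorem}

The order of magnitude $\Delta^2$ is the right one, in the sense that
$\gamma$ has to tend to zero with $\eps$
(Observation~\ref{obs:bipartite} below).

For a graph $H$, let $p_H(\Delta)$ be the least integer that can
replace $2\Delta$ in Theorem~\ref{t:haxell} when $G$ has no subgraph
isomorphic to $H$. We determine its asymptotic value for every $H$
that is not a forest:

\begin{theorem}\label{t:free}
  Let $H$ be a fixed graph containing a cycle.
  \begin{enumerate}[\quad(i)]
  \item If $H$ is not bipartite, then $p_H(\Delta)=2\Delta$.
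  \item If $H$ is bipartite, then
    \begin{equation*}
      \Delta+1\leq p_H(\Delta)\leq
      \Delta+O\Bigl(\Delta\cdot\frac{\ln\ln\Delta}{\ln\Delta}\Bigr).
    \end{equation*}
  \end{enumerate}
\end{theorem}
The new part here is the upper bound in (ii). The other assertions
follow from the results mentioned above.

As for induced 4-cycles, the suggestion from~\cite{ABJ} is
asymptotically correct in the absence of cliques of linear size, but
in general it fails by a constant factor:

\begin{theorem}\label{t:induced}
  The following holds for graphs with no induced 4-cycle.
  \begin{enumerate}[\quad(i)]
  \item For every $\eps>0$ there are $\beta>0$ and $\Delta_0$ such
    that the following is true for $\Delta\geq\Delta_0$. If such a
    graph has maximum degree at most $\Delta$ and no clique with at
    least $\beta\Delta$ vertices, then every partition of its vertex
    set into parts of size at least $(1+\eps)\Delta$ has an
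    independent transversal.
  \item For every positive integer $\Delta\equiv2\pmod3$, some such
    graph of maximum degree $\Delta$ has a vertex partition into parts
    of size greater than $7\Delta/6$ with no independent transversal.
  \end{enumerate}
\end{theorem}
For $\Delta=2$, examples as in (ii) go back
to~\cite{AHHS,HW:constructing}, and ours are obtained by blowing up
the 7-cycle. We do not determine the optimal constant when large
cliques are allowed; it lies between $7/6$ and $2$.

The upper bounds rest on the theorem of Aharoni and Berger~\cite{AB}
on the intersection of a matroid and a simplicial complex, together
with a new estimate of the connectivity of independence complexes
(Theorem~\ref{t:conn}). In Section~\ref{sec:partitions}, we describe
two operations on vertex-partitioned graphs.
Section~\ref{sec:complexes} collects the topological tools, and the
connectivity estimate is proved in Section~\ref{sec:weightings}. We
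deduce Theorems~\ref{t:main}--\ref{t:induced} in
Section~\ref{sec:proof}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Partitions}\label{sec:partitions}

Our lower bounds come from a merging operation which originates
in~\cite{ST} and was developed by Haxell and
Wdowinski~\cite{HW:constructing}. We include a proof of the form that
we need.

\begin{lemma}\label{l:merge}
  Let $m$ be a positive integer. Let $B$ be a graph with a vertex
  partition $U_1,\dots,U_r$ into parts of size at most $m$ that has no
  independent transversal. If $\size{V(B)}>(r-1)m$, then some disjoint
  union of copies of $B$ has a vertex partition into parts of size at
  least $m$ with no independent transversal.
\end{lemma}
\begin{proof}
  The \emph{deficit} of a part $W$ is $\max(0,m-\size W)$. Among the
  partitions of disjoint unions of copies of $B$ that have no
  independent transversal, choose one whose total deficit is minimum.
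  Call its graph $G$, and suppose that some part $W$ has $\size W<m$.

  Add a new copy of $B$ with its parts $U_1,\dots,U_r$. Dissolve $W$
  by distributing its vertices among $U_1,\dots,U_r$, filling these
  parts up to size $m$ for as long as possible. The total deficit of
  the $r$ new parts is
  \begin{equation*}
    \max\bigl(0,\,rm-\size{V(B)}-\size W\bigr)<m-\size W,
  \end{equation*}
  so the new partition has an independent transversal $T$. If $T$
  meets $W$, then it contains an independent transversal of the
  original partition of $G$. Otherwise, it contains one of
  $U_1,\dots,U_r$. Both cases are impossible.
\end{proof}

Applying the lemma to $K_{\Delta,b}$ and its two color classes, we
recover a known family of examples:

\begin{observation}\label{obs:bipartite}
  For integers $1\leq b\leq\Delta$, some disjoint union of copies of
  $K_{\Delta,b}$ has a vertex partition into parts of size at least
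  $\Delta+b-1$ with no independent transversal. Every edge of this
  graph lies in fewer than $b\Delta$ cycles of length four.
\end{observation}

The second operation scales the parameters down. For real numbers $D$,
$m$ and $q$, a \emph{$(D,m,q)$-system} is a graph of maximum degree at
most $D$ in which every edge lies in at most $q$ cycles of length
four, together with a partition of its vertex set into parts of size
at least $m$. A \emph{subsystem} is an induced subgraph with the
inherited partition. The following lemma adapts the random halving
argument used in~\cite{LS}.

\begin{lemma}\label{l:halve}
  If $D$ is sufficiently large and $D\leq m\leq2D$, then every
  $(D,m,q)$-system has a subsystem which is a $(D',m',q')$-system,
  where
  \begin{equation*}
    D'=\frac D2+D^{2/3},\qquad m'=\frac m2-D^{2/3},\qquad
    q'=\frac q4+D^{5/3}.
  \end{equation*}
\end{lemma}
\begin{proof}
  We may assume that every part has exactly $\lceil m\rceil$ vertices.
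  Keep each vertex independently with probability $1/2$. We have to
  avoid three kinds of events:
  \begin{enumerate}[\quad(a)]
  \item more than $D'$ neighbors of a given vertex are kept,
  \item fewer than $m'$ vertices of a given part are kept,
  \item for a given edge $e$, more than $q'$ of the 4-cycles through
    $e$ have both of their two other vertices kept.
  \end{enumerate}
  The count in (a) or (b) depends on at most $3D$ choices, and each
  choice changes it by at most $1$. The count in (c) has expectation
  at most $q/4$. It depends on at most $2D$ choices, and each choice
  changes it by at most $2D$. By the bounded differences
  inequality~\cite{McD}, each event has probability at most
  $\exp(-D^{1/3}/4)$.

  The choice made at one vertex is involved in at most
  $D+1+D^2\leq3D^2$ events. Hence each event is mutually independent
  of all but at most $9D^3$ others. For large $D$, the Lov\'{a}sz
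  Local Lemma (see~\cite{AS}) shows that with positive probability,
  none of the events occurs.
\end{proof}

We will bound the number of 4-cycles by means of the following fact.
It holds because a 4-cycle $xzvz'$ through the edge $xz$ is determined
by the ordered pair $(v,z')$.

\begin{observation}\label{obs:count}
  If an edge $xz$ lies in $q$ cycles of length four, then the subgraph
  induced by $N(x)\cup N(z)$ has at least $q/2$ edges.
\end{observation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Complexes}\label{sec:complexes}

The material of this section is standard, and our conventions are
those of~\cite{AB}.

A \emph{complex} $\CC$ on a finite set $E$ is a nonempty family of
subsets of $E$, its \emph{faces}, which is closed under taking
subsets. For $X\sub E$, the faces contained in $X$ form a complex
$\CC[X]$. For a vertex $u$ of $\CC$, we put $\CC-u=\CC[E\sm\{u\}]$,
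and $\lk_\CC(u)$ is the complex of all faces $A$ of $\CC-u$ such that
$A\cup\{u\}\in\CC$.

The parameter $\eta(\CC)$ is the topological connectivity of the
geometric realization of $\CC$, increased by~2. In particular,
$\eta(\{\emptyset\})=0$, and $\eta(\CC)=\infty$ if $\CC$ is a cone.
The following recursion can be found in~\cite[Corollary~2.4]{AB}:

\begin{lemma}\label{l:link}
  For every vertex $u$ of a complex $\CC$,
  \begin{equation*}
    \eta(\CC)\geq\min\bigl(\eta(\CC-u),\ \eta(\lk_\CC(u))+1\bigr).
  \end{equation*}
\end{lemma}

Connectivity is linked to transversals by the topological version of
Hall's theorem~\cite{AH,Mes:clique}. We use its extension to
matroids~\cite[Theorem~4.5]{AB}:

\begin{theorem}\label{t:ab}
  Let $\MM$ be a matroid and $\CC$ a complex, both on a set $E$. If
  \begin{equation*}
    \eta(\CC[X])\geq\rank_\MM(E)-\rank_\MM(E\sm X)
  \end{equation*}
  for all $X\sub E$, then some base of $\MM$ is a face of $\CC$.
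\end{theorem}

The independent sets of a graph $H$ form its \emph{independence
  complex} $\II(H)$. We abbreviate $\eta(\II(H))$ to $\eta(H)$. If $H$
has an isolated vertex, then $\II(H)$ is a cone and $\eta(H)=\infty$.
For other graphs, we have the following familiar consequence of
Lemma~\ref{l:link}:

\begin{lemma}\label{l:branch}
  Let $v$ be a non-isolated vertex of a graph $H$. There are a
  neighbor $u$ of $v$ and a nonempty set $R\sub N(u)\cup N(v)$ such
  that
  \begin{equation*}
    \eta(H)\geq\eta(H-R)+1.
  \end{equation*}
\end{lemma}
\begin{proof}
  Let $u_1,\dots,u_d$ be the neighbors of $v$. Put
  $H_i=H-\{u_1,\dots,u_i\}$ for $0\leq i\leq d$, and
  $R_i=\{u_1,\dots,u_i\}\cup N(u_i)$ for $1\leq i\leq d$. The link of
  $u_i$ in $\II(H_{i-1})$ is $\II(H-R_i)$, so Lemma~\ref{l:link} gives
  \begin{equation*}
    \eta(H_{i-1})\geq\min\bigl(\eta(H_i),\ \eta(H-R_i)+1\bigr).
  \end{equation*}
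  Since $v$ is isolated in $H_d$, we have $\eta(H_d)=\infty$. Thus
  $\eta(H)\geq\eta(H-R_i)+1$ for some $i$.
\end{proof}

The set $R$ has at most $2\Delta$ vertices if $H$ has maximum degree
at most $\Delta$. Iterating the lemma therefore yields
$\eta(H)\geq\size{V(H)}/(2\Delta)$, a form of Meshulam's domination
bound~\cite{Mes:domination}. Combined with Theorem~\ref{t:ab}, this
proves Theorem~\ref{t:haxell}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Weightings}\label{sec:weightings}

In this section, we nearly double the above bound on $\eta$ for graphs
with few 4-cycles.

\begin{theorem}\label{t:conn}
  Let $\Delta\geq3$, $q\geq0$ and $0<\theta<1/6$ be real numbers such
  that
  \begin{equation}\label{eq:hyp}
    (q+2\Delta)\ln\Delta\leq2\,\theta^{2+2/\theta}\Delta^2.
  \end{equation}
  If $G$ has maximum degree at most $\Delta$ and each of its edges
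  lies in at most $q$ cycles of length four, then
  \begin{equation*}
    \eta(G)\geq(1-6\theta)\cdot\frac{\size{V(G)}}{\Delta}.
  \end{equation*}
\end{theorem}

The idea is to measure a graph by the optimum of a smoothed fractional
packing problem instead of by its order. We place weights on the
vertices and penalize each neighborhood whose weight comes close
to~$1$. (An exponential penalty is the usual way of smoothing packing
constraints.) In Lemma~\ref{l:branch}, deleting $N(u)$ then costs at
most~$1$. The vertex $v$, however, is ours to choose. For a good
choice, deleting $N(v)$ lowers many penalties by a small amount each,
and this pays for almost all of the lost weight.

Fix $G$, $\Delta$, $q$ and $\theta$ as in the theorem, and put
\begin{equation*}
  \lambda=\frac{\ln\Delta}{\theta},\qquad M=\theta^{-1/\theta}.
\end{equation*}
With this notation, \eqref{eq:hyp} reads
\begin{equation}\label{eq:hyp2}
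  \frac\lambda2\cdot\Bigl(\frac M\Delta\Bigr)^2(q+2\Delta)\leq\theta.
\end{equation}
For $t\geq0$, define
\begin{equation*}
  h(t)=\frac{(1+\Delta t)^{1-\theta}-1}{(1-\theta)\Delta},\qquad
  g(t)=\frac{e^{\lambda(t-1)}}{\lambda}.
\end{equation*}

\begin{lemma}\label{l:h}
  For $t\geq0$, the following holds:
  \begin{enumerate}[\quad(i)]
  \item $0<h'(t)\leq1$ and $t\,h'(t)\leq h(t)\leq t$,
  \item $h(t)-t\,h'(t)\leq\theta t$,
  \item if $t>M/\Delta$, then $h(t)\leq2\theta t$.
  \end{enumerate}
\end{lemma}
\begin{proof}
  Part (i) holds because $h(0)=0$ and $h'(t)=(1+\Delta t)^{-\theta}$
  is decreasing. Next,
  \begin{equation*}
    (1-\theta)h(t)\leq
    \frac{(1+\Delta t)^{1-\theta}-(1+\Delta t)^{-\theta}}{\Delta}
    =t\,h'(t).
  \end{equation*}
  This gives $h(t)-t\,h'(t)\leq\theta h(t)\leq\theta t$, which is
  (ii). For $t>M/\Delta$ we have $h'(t)\leq M^{-\theta}=\theta$, so
  the same inequality gives (iii).
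\end{proof}

Let $H$ be an induced subgraph of $G$. A \emph{weighting} of $H$ is a
function $w\colon V(H)\to[0,\infty)$, and $w(A)$ denotes the sum of
the weights in a set $A$. The \emph{value} of $w$ is
\begin{equation*}
  f_H(w)=\sum_{z\in V(H)}h(w(z))-\sum_{x\in V(H)}g\bigl(w(N_H(x))\bigr).
\end{equation*}
If $H$ has no isolated vertex, then $f_H(w)$ tends to $-\infty$ as the
largest weight tends to infinity. Hence $f_H$ attains its maximum, and
we call a weighting of maximum value \emph{optimal}.

In Lemmas~\ref{l:optimal}--\ref{l:loss}, $H$ is an induced subgraph of
$G$ with at least one vertex and no isolated vertex, $w$ is an optimal
weighting of $H$, and neighborhoods are taken in $H$. For $x\in V(H)$,
we write
\begin{equation*}
  L(x)=w(N(x)),\qquad y(x)=g'(L(x))=e^{\lambda(L(x)-1)}.
\end{equation*}

\begin{lemma}\label{l:optimal}
  Every vertex $z$ of positive weight satisfies
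  \begin{equation}\label{eq:stationary}
    \sum_{x\in N(z)}y(x)=h'(w(z))\leq1.
  \end{equation}
  Moreover, $L(x)\leq1$ for every vertex $x$.
\end{lemma}
\begin{proof}
  If $w(z)>0$, then the partial derivative of $f_H$ with respect to
  $w(z)$ vanishes, which gives~\eqref{eq:stationary}. If $L(x)>0$,
  then $x$ has a neighbor of positive weight. Thus $y(x)\leq1$
  by~\eqref{eq:stationary}, which means that $L(x)\leq1$.
\end{proof}

Let $S$ be the set of vertices $z$ of $H$ with $0<w(z)\leq M/\Delta$.
For $v\in V(H)$, put
\begin{equation*}
  Q(v)=\frac\lambda2\sum_{x\in V(H)}y(x)\cdot
  w\bigl(N(x)\cap N(v)\cap S\bigr)^2.
\end{equation*}
This quantity will bound the second-order error caused by deleting
neighbors of $v$. The next lemma is the only place where the
assumption on 4-cycles is used.

\begin{lemma}\label{l:choice}
  Some vertex $v$ of $H$ satisfies $Q(v)\leq\theta$.
\end{lemma}
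\begin{proof}
  If $S$ is empty, then any vertex will do. Otherwise, we average over
  $S$. Expanding the square, we get
  \begin{equation*}
    \sum_{v\in S}w(v)Q(v)=\frac\lambda2\sum_{z\in S}w(z)
    \sum_{x\in N(z)}y(x)\sum_{(v,z')}w(v)\,w(z'),
  \end{equation*}
  where the last sum is over the pairs $(v,z')\in S\times S$ with
  $v\in N(z)$ and $z'\in N(v)\cap N(x)$.

  Fix $z$ and $x$. At most $\Delta$ of these pairs have $v=x$, and at
  most $\Delta$ have $z'=z$. Every other pair determines a 4-cycle
  $xzvz'$ through the edge $xz$, and different pairs determine
  different cycles. The last sum is therefore at most
  $(M/\Delta)^2(q+2\Delta)$. By~\eqref{eq:hyp2}
  and~\eqref{eq:stationary},
  \begin{equation*}
    \sum_{v\in S}w(v)Q(v)\leq\theta\sum_{z\in S}w(z)\sum_{x\in N(z)}y(x)
    \leq\theta\,w(S).
  \end{equation*}
  Since $w(S)>0$, the lemma follows.
\end{proof}

\begin{lemma}\label{l:loss}
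  Let $u,v\in V(H)$, where $Q(v)\leq\theta$, and let
  $R\sub N(u)\cup N(v)$. The restriction $w'$ of $w$ to $H-R$
  satisfies
  \begin{equation*}
    f_{H-R}(w')\geq f_H(w)-(1+3\theta).
  \end{equation*}
\end{lemma}
\begin{proof}
  Split $R$ into the three sets
  \begin{equation*}
    R_1=R\cap N(v)\cap S,\qquad R_2=(R\cap N(v))\sm S,\qquad
    R_3=R\sm N(v),
  \end{equation*}
  and put $d(x)=w(N(x)\cap R_1)$ for $x\in V(H)$. The neighborhood of
  a vertex $x$ in $H-R$ has weight at most $L(x)-d(x)$. As $g$ is
  positive and increasing,
  \begin{equation}\label{eq:restrict}
    f_{H-R}(w')\geq\sum_{z\in V(H)\sm R}h(w(z))
    -\sum_{x\in V(H)}g\bigl(L(x)-d(x)\bigr).
  \end{equation}
  Using $e^{-t}\leq1-t+t^2/2$ for $t\geq0$ and
  $\lambda g(L(x))=y(x)$, we obtain
  \begin{equation*}
    g\bigl(L(x)-d(x)\bigr)=g(L(x))\,e^{-\lambda d(x)}
    \leq g(L(x))-y(x)d(x)+\frac\lambda2\,y(x)d(x)^2.
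  \end{equation*}
  We sum this over $x\in V(H)$. The quadratic terms add up to at most
  $Q(v)$, since $R_1\sub N(v)\cap S$. For the linear terms,
  \eqref{eq:stationary} gives
  \begin{equation*}
    \sum_{x\in V(H)}y(x)d(x)=\sum_{z\in R_1}w(z)\sum_{x\in N(z)}y(x)
    =\sum_{z\in R_1}w(z)\,h'(w(z)).
  \end{equation*}
  Substituting into~\eqref{eq:restrict}, we find
  \begin{align*}
    f_H(w)-f_{H-R}(w')
    &\leq\sum_{z\in R_1}\Bigl(h(w(z))-w(z)h'(w(z))\Bigr)
      +\sum_{z\in R_2\cup R_3}h(w(z))+Q(v)\\
    &\leq\theta\,w(R_1)+2\theta\,w(R_2)+w(R_3)+\theta\\
    &\leq2\theta L(v)+L(u)+\theta.
  \end{align*}
  The second inequality follows from Lemma~\ref{l:h}, because each
  vertex of $R_2$ has weight $0$ or weight greater than $M/\Delta$.
  The third one holds since $R_1\cup R_2\sub N(v)$ and $R_3\sub N(u)$.
  By Lemma~\ref{l:optimal}, the last expression is at most
  $1+3\theta$.
\end{proof}

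\begin{proof}[Proof of Theorem~\ref{t:conn}]
  We show by induction on $\size{V(H)}$ that
  \begin{equation}\label{eq:induction}
    (1+3\theta)\,\eta(H)\geq f_H(w)
  \end{equation}
  for every induced subgraph $H$ of $G$ and every weighting $w$ of
  $H$. Both sides are zero if $H$ has no vertices, and the left hand
  side is infinite if $H$ has an isolated vertex. In the remaining
  case, we may assume that $w$ is optimal. Choose $v$ by
  Lemma~\ref{l:choice}, and then $u$ and $R$ by Lemma~\ref{l:branch}.
  The induction hypothesis and Lemma~\ref{l:loss} yield
  \begin{equation*}
    (1+3\theta)\,\eta(H)\geq(1+3\theta)+f_{H-R}(w')\geq f_H(w),
  \end{equation*}
  which proves~\eqref{eq:induction}.

  Now give every vertex of $G$ the weight $t=(1-\theta)/\Delta$. By
  Lemma~\ref{l:h}(i),
  \begin{equation*}
    h(t)\geq t\,h'(t)\geq2^{-\theta}t\geq\frac{(1-\theta)^2}{\Delta}.
  \end{equation*}
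  Every neighborhood has weight at most $1-\theta$, so its penalty is
  at most $g(1-\theta)=1/(\lambda\Delta)\leq\theta/\Delta$. The value
  of this weighting is thus at least $(1-3\theta)\size{V(G)}/\Delta$.
  Since $(1-3\theta)/(1+3\theta)\geq1-6\theta$, the theorem follows
  from~\eqref{eq:induction}.
\end{proof}

The consequence that we need holds for arbitrary matroids.

\begin{corollary}\label{cor:base}
  Let $G$, $\Delta$, $q$ and $\theta$ be as in Theorem~\ref{t:conn}.
  Every matroid on $V(G)$ with at least $\Delta/(1-6\theta)$ pairwise
  disjoint bases has a base which is an independent set of $G$. In
  particular, every partition of $V(G)$ into parts of size at least
  $\Delta/(1-6\theta)$ has an independent transversal.
\end{corollary}
\begin{proof}
  Let $\MM$ be such a matroid, let $X\sub V(G)$, and put
  \begin{equation*}
    k=\rank_\MM(V(G))-\rank_\MM(V(G)\sm X).
  \end{equation*}
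  Each base has at least $k$ elements in $X$, so
  $\size X\geq k\Delta/(1-6\theta)$. Theorem~\ref{t:conn}, applied to
  $G[X]$, gives $\eta(G[X])\geq k$. This is the condition of
  Theorem~\ref{t:ab} for $\CC=\II(G)$. For the second assertion, take
  the matroid whose bases are the transversals of the partition.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Proofs of Theorems~\ref{t:main}--\ref{t:induced}}
\label{sec:proof}

Corollary~\ref{cor:base} would give Theorem~\ref{t:main} at once if it
were not for the factor $\ln\Delta$ in~\eqref{eq:hyp}. We deal with
this factor by first reducing the degrees to a constant.

\begin{proof}[Proof of Theorem~\ref{t:main}]
  We may assume that $\eps\leq1$. Put $\theta=\eps/18$, so that
  \begin{equation}\label{eq:theta}
    (1-6\theta)(1+\eps/2)\geq1.
  \end{equation}
  Choose $T\geq216$ so large that Lemma~\ref{l:halve} applies to all
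  $D\geq T$, and
  \begin{equation}\label{eq:T}
    48\,T^{-1/3}\leq\frac\eps2,\qquad
    \Bigl(33\,T^{-1/3}+\frac4T\Bigr)\ln T\leq2\,\theta^{2+2/\theta}.
  \end{equation}
  We prove the theorem with $\Delta_0=T$ and $\gamma=T^{-1/3}$.

  A graph and a partition as in the theorem form a
  $(D_0,m_0,q_0)$-system, where $D_0=\Delta$, $m_0=(1+\eps)\Delta$ and
  $q_0=\gamma\Delta^2$. Define $(D_{i+1},m_{i+1},q_{i+1})$ from
  $(D_i,m_i,q_i)$ by the formulas in Lemma~\ref{l:halve}, and stop at
  the first index $j$ with $D_j<T$. For $i<j$ we have
  $D_i/2\leq D_{i+1}\leq2D_i/3$. Hence $j$ exists and $D_j\geq T/2$,
  and the numbers $\delta_i=D_i^{-1/3}$ satisfy
  \begin{equation*}
    \sum_{i<j}\delta_i\leq T^{-1/3}\sum_{k\geq0}(2/3)^{k/3}
    \leq8\,T^{-1/3}.
  \end{equation*}
  Put $\mu_i=m_i/D_i$ and $\kappa_i=q_i/D_i^2$. As long as
  $1\leq\mu_i\leq2$, we have
  \begin{equation*}
    \mu_i\geq\mu_{i+1}=\frac{\mu_i-2\delta_i}{1+2\delta_i}
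    \geq\mu_i-6\delta_i,\qquad
    \kappa_{i+1}\leq\kappa_i+4\delta_i.
  \end{equation*}
  By induction and~\eqref{eq:T}, it follows that
  $1+\eps/2\leq\mu_i\leq2$ for all $i\leq j$, and that
  $\kappa_j\leq33\,T^{-1/3}$.

  We can therefore apply Lemma~\ref{l:halve} $j$ times and obtain a
  subsystem which is a $(D_j,m_j,q_j)$-system. By~\eqref{eq:T},
  \begin{equation*}
    (q_j+2D_j)\ln D_j\leq\Bigl(33\,T^{-1/3}+\frac4T\Bigr)D_j^2\ln T
    \leq2\,\theta^{2+2/\theta}D_j^2,
  \end{equation*}
  and $m_j\geq D_j/(1-6\theta)$ by~\eqref{eq:theta}.
  Corollary~\ref{cor:base} provides an independent transversal of the
  subsystem, which is also one of the original partition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:free}]
  Part (i) follows from Theorem~\ref{t:haxell} and
  Observation~\ref{obs:bipartite} with $b=\Delta$. The lower bound in
  (ii) follows from the same observation with $b=1$, since $H$ is not
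  a subgraph of a forest.

  For the upper bound, let $s=\size{V(H)}$. A graph $G$ that does not
  contain $H$ does not contain $K_{s,s}$. By the theorem of
  K\H{o}v\'{a}ri, S\'{o}s and Tur\'{a}n~\cite{KST}, any set of at most
  $2\Delta$ vertices of $G$ induces $O(\Delta^{2-1/s})$ edges. If $G$
  has maximum degree at most $\Delta$, then
  Observation~\ref{obs:count} shows that each edge lies in at most
  $q=O(\Delta^{2-1/s})$ cycles of length four.

  Put $\theta=4s\ln\ln\Delta/\ln\Delta$. For large $\Delta$ we have
  $1/\ln\Delta\leq\theta<1/6$, and so
  \begin{equation*}
    \theta^{2+2/\theta}\geq(\ln\Delta)^{-2-2/\theta}
    =(\ln\Delta)^{-2}\,\Delta^{-1/(2s)}.
  \end{equation*}
  Thus \eqref{eq:hyp} holds when $\Delta$ is large. By
  Corollary~\ref{cor:base}, parts of size at least
  $\Delta/(1-6\theta)=\Delta+O(\theta\Delta)$ suffice.
\end{proof}

The last proof uses a theorem of Gy\'{a}rf\'{a}s, Hubenko and
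Solymosi~\cite{GHS}. It states that for every $c>0$ there is $c'>0$
such that every graph with $n$ vertices, at least $cn^2$ edges and no
induced 4-cycle has a clique with at least $c'n$ vertices.

\begin{proof}[Proof of Theorem~\ref{t:induced}]
  (i) Take $\gamma$ and $\Delta_0$ from Theorem~\ref{t:main}, let $c'$
  correspond to $c=\gamma/8$, and put $\beta=c'\sqrt\gamma$. Suppose
  that some edge lies in more than $\gamma\Delta^2$ cycles of length
  four. By Observation~\ref{obs:count}, there is an induced subgraph
  with $n\leq2\Delta$ vertices and more than $\gamma\Delta^2/2$ edges.
  This subgraph has at least $cn^2$ edges, and
  $n\geq\sqrt\gamma\,\Delta$. It therefore contains a clique with at
  least $\beta\Delta$ vertices, contrary to the assumption. Hence
  Theorem~\ref{t:main} applies.

  (ii) Write $\Delta=3t-1$. Consider the 7-cycle with vertices
  $0,1,\dots,6$ in cyclic order. Its independent sets of size three
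  are the sets $\{i,i+2,i+4\}$ (modulo~7), and none of them is a
  transversal of the partition
  \begin{equation*}
    \{0,2\},\qquad\{1,4,6\},\qquad\{3,5\}.
  \end{equation*}
  Form a graph $B$ by replacing each vertex with a clique of size $t$
  and each edge with a complete bipartite graph. Then $B$ is
  $\Delta$-regular. An induced 4-cycle cannot contain two vertices of
  the same clique, as these have the same closed neighborhood. It
  would thus come from a 4-cycle in the 7-cycle, so $B$ has no induced
  4-cycle.

  The graph $B$ inherits a partition into parts of sizes $2t$, $3t$
  and $2t$ with no independent transversal. Put
  $m=\lceil7t/2\rceil-1$. Since $m\geq3t$ and $\size{V(B)}=7t>2m$,
  Lemma~\ref{l:merge} gives a disjoint union of copies of $B$ and a
  partition into parts of size at least $m$ with no independent
  transversal. Finally, $m\geq7t/2-1>7\Delta/6$, as required.
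\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
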